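\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx}
\usepackage{amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin*}{Definition}

\begin{document}

\title{Exchanging Spheres Tames H\"older Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman and Starbird conjectured that a finite group acting on a 3-manifold with subexponential modulus of continuity is conjugate to a smooth action. This note proves the conjecture on closed manifolds for actions that are H\"older continuous with exponent at least $9/10$, and for reflections of $S^3$ with exponent greater than $(\sqrt5-1)/2$. No differentiability, weak or otherwise, is assumed. Smaller exponents remain open.
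\end{abstract}

\maketitle

\section{Introduction and Theorems}

Smooth actions of finite groups on 3-manifolds are well understood, the proof of the Smith conjecture \cite{MB84} being the best known part of the story. Continuous actions are another matter. Bing \cite{Bin52} found an involution of $S^3$ that fixes a wild 2-sphere, and Montgomery and Zippin \cite{MZ54} found one that fixes a wild circle. Freedman and Starbird \cite{FS22} showed that Bing's involution has a nearly exponential modulus of continuity in every system of coordinates, so that it is never H\"older. They went on to propose the \emph{Gap Conjecture}: if every element of a finite group acting on a 3-manifold has subexponential modulus of continuity, then the action is conjugate to a smooth one.

The argument of \cite{FS22} is tied to Bing's nested solid tori and their ramifications. For an arbitrary action there is no such picture. According to the survey \cite{DPT25}, the best published positive result is that of Grillet \cite{Gri22}, who treats cyclic groups of $(1+\frac1{4000})$-bi-Lipschitz maps. Hamilton \cite{Ham07} has announced that quasiconformal reflections are tame, a question raised in \cite[Question 26]{HS97}. In the other direction, Onninen and Pankka \cite{OP19} built wild involutions in $W^{1,p}$ for $p<2$. These results all concern maps with derivatives, whereas the conjecture speaks only of a modulus of continuity.

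We prove the conjecture for H\"older exponents near 1: above $(\sqrt5-1)/2$ for reflections (Theorem \ref{thm:mirror}), and from $9/10$ on for all finite groups (Theorem \ref{thm:all}). We do not reach the whole conjecture. Smaller exponents, and subexponential moduli that are not H\"older, are left open.

The method loosely resembles that of Freedman's note on packing links \cite{Fre23}. There one fixes a fine cell structure and replaces each of many copies of an object by a finite record. Parts of copies can then be exchanged, and a pigeonhole count finishes the argument. Freedman remarked that a polynomial packing bound might give another route to \cite{FS22}. Manin and Portnoy \cite{MP23} showed that no such bound holds. Our copies are spheres, and the record of a sphere lists how often it meets each edge of a triangulation. Exchanging parts produces a stack of spheres with the same record as its translates, and counting shows that the innermost sphere cannot reach the fixed set.

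Throughout, $M$ is a closed connected smooth 3-manifold with a compatible triangulation, and actions are effective. An action is \emph{$\alpha$-H\"older} if each group element is. We quote four facts.
\begin{enumerate}
\item[(A)] (Smith theory; see \cite{Bor60} and \cite[\S1]{Par21}.) The fixed set of a homeomorphism of prime order is a topological submanifold. Near a 1-dimensional component, an \emph{axis}, the map preserves orientation. Near a 2-dimensional component, a \emph{mirror}, it is an involution interchanging the two local sides.
\item[(B)] (\cite[Theorem 1.1 and \S1]{Par21}.) Every finite group action on $M$ is a uniform limit of PL actions. After a conjugation the action is PL wherever it is free, and the approximations can then be chosen to agree with it outside any given neighborhood of the non-free set.
\item[(C)] (\cite{Bin61}, \cite{Can73}.) A closed surface $F\subset M$ is tame if each neighborhood $O$ of each $x\in F$ contains a neighborhood $V_0$ of $x$ such that all loops in $V_0\setminus F$ contract in $O\setminus F$. A simple closed curve $F$ is tame if the same holds for the loops that are null-homologous in $V_0\setminus F$.
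\item[(D)] (\cite{MY80}, \cite{Dun85}.) If a finite group acts piecewise linearly on a compact 3-manifold in $\R^3$, then $\pi_2$ is generated, as a $\pi_1$-module, by embedded spheres each of which is equal to or disjoint from each of its translates.
\end{enumerate}

The idea is clearest for reflections.

\begin{thm}\label{thm:mirror}
If an involution of $M$ is $\alpha$-H\"older with $\alpha>(\sqrt5-1)/2$, then its mirrors are tame. In particular, such an involution of $S^3$ that fixes a 2-sphere is conjugate to the standard reflection.
\end{thm}

We set up the proof so that it can be used again. Let $G=\langle\sigma\rangle$ have prime order $q$ and act with fixed set $F$, and let $x$ be a non-isolated point of $F$. We work in a bi-Lipschitz PL chart about $x$ and put $\rho(y)=\dist(y,F)$. Let $\Omega$ be a small round ball centered at $x$. Let $U$ be one local side of $F$ if $x$ is on a mirror, and the whole local complement of $F$ if $x$ is on an axis. The symbol $\lesssim$ denotes an inequality up to a constant factor.

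A H\"older image of a segment may have infinite length. What we measure is the length of a shortcut inside the image of a thin neighborhood of the segment.

\begin{defin*}
A \emph{spindle} for a segment $e$ is a convex polyhedron $P_e$, of diameter at most $2|e|$, that has the ends of $e$ as vertices and the rest of $e$ in its interior. A \emph{harness} is a rectilinear complex $\T$, locally finite in $U$ and covering $U\cap\Omega$, whose simplices shrink as they approach $F$. Each edge $e$ is given a spindle $P_e\subset U$ and a \emph{cost} $\lambda(e)$, subject to three conditions.
\begin{enumerate}
\item[(i)] Two spindles meet at most in a common end, and $P_e\cap gP_{e'}=\emptyset$ for all $e,e'$ and all $g\neq1$.
\item[(ii)] For each $g\in G$, the ends of $ge$ are joined through $g(\inter P_e)$ by a locally polygonal path $p_{g,e}$ of length at most $\lambda(e)$.
\item[(iii)] Each vertex $y$ in the concentric ball $\frac12\Omega$ is the start of a \emph{leash}, an infinite edge path converging to a point of $F$. As $\rho(y)\to0$, the costs of the edges at $y$, the total cost of the leash and its diameter all tend to 0 uniformly.
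\end{enumerate}
\end{defin*}

Put $\theta=(1-\alpha)/\alpha^2$. Then $\theta<1$ exactly when $\alpha>(\sqrt5-1)/2$.

\begin{lemma}\label{lm:cost}
Suppose the action is $\alpha$-H\"older and $\theta<1$. Let $w\le|e|\le1$, and suppose that about each $y\in e$ the spindle $P_e$ contains a ball of radius comparable to $s(y)=\min(w,\dist(y,\partial e))$. Then \textup{(ii)} holds with $\lambda(e)\lesssim|e|\,w^{-\theta}$.
\end{lemma}

\begin{proof}
Since $g^{-1}$ is $\alpha$-H\"older, $g(\inter P_e)$ contains a ball of radius $cs^{1/\alpha}$ about $gy$. Since $g$ is $\alpha$-H\"older, a subsegment of length $c's^{1/\alpha^2}$ at $y$ is carried into this ball. Divide $e$ into such subsegments and replace the image of each by its chord. The resulting path has length $\lesssim\int_e s^{1/\alpha-1/\alpha^2}=\int_e s^{-\theta}\lesssim|e|w^{-\theta}$.
\end{proof}

In the situation of Theorem \ref{thm:mirror}, harnesses of arbitrarily small mesh now exist. Take a Whitney triangulation of $U$, whose simplices have finitely many shapes and size comparable to a small multiple of $\rho$. Give each edge a narrow double pyramid as its spindle. Condition (i) holds because $\sigma U\cap U=\emptyset$, and Lemma \ref{lm:cost} gives $\lambda(e)\lesssim\rho^{1-\theta}$. For the leash of $y$, use edges of the simplices that meet the segment from $y$ to a nearest point of $F$. There are boundedly many at each dyadic scale, so the total cost is $\lesssim\rho(y)^{1-\theta}$.

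Here is what a harness buys.

\begin{lemma}\label{lm:enclose}
Suppose there are harnesses of arbitrarily small mesh. Then each neighborhood $O$ of $x$ contains a neighborhood $V$ with the following property. If $A\subset V\cap U$ is a continuum, and some tame sphere in $V\setminus GA$ separates $A$ from $\sigma A$, then $A$ lies in a 3-ball in $O\setminus F$.
\end{lemma}

Its proof needs two lemmas from PL topology. The first lets a sphere profit from a shortcut, even a knotted one.

\begin{lemma}\label{lm:fold}
Let $e$ be an unknotted proper arc in a PL ball $P\subset\R^3$. Let $S\not\subset P$ be a PL sphere transverse to $\partial P$ and missing $\partial e$. If some path in $P$ joins the ends of $e$ and meets $S$ in $m$ points, then there is a PL sphere $S'$ that agrees with $S$ outside $\inter P$ and meets $e$ transversely in at most $m$ points.
\end{lemma}

\begin{proof}
The components of $S\cap P$ are planar surfaces with boundary, and each separates $P$. In their dual tree $T$, the regions containing the ends of $e$ are at distance at most $m$.

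Remove these surfaces and span the circles of $S\cap\partial P$ by disjoint disks. Choose the disks so that $e$ meets only those that separate its ends, once each. Their dual tree $T_0$ maps simplicially onto $T$, and $e$ traces a geodesic in $T_0$.

If the map is not injective, two edges at a common vertex have the same image. Join the two corresponding surfaces by a thin tube through the region they share. Run the tube along $e$ if $e$ passes from one to the other through that region, and let it miss $e$ otherwise. This folds the two edges together. The new tree still maps onto $T$, and $e$ still traces a geodesic.

Repeat until the tree is $T$. The new surfaces are planar and group the boundary circles exactly as $S\cap P$ did. So together with $S\setminus P$ they form a sphere, which $e$ meets at most $m$ times.
\end{proof}

The second lemma is the exchange argument.

\begin{lemma}\label{lm:exchange}
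Let $G$ act simplicially on a compact connected triangulated 3-manifold $Y\subset\R^3$, and let $a$ be a vertex. Call a PL sphere in $\inter Y$, in general position, \emph{admissible} if it separates two points of $Ga$. Its \emph{record} is the vector listing its number of intersections with each edge. Let $\bar v$ be a $G$-invariant average of finitely many such records.

Then for some $N\geq1$ there is a normal surface $\mathcal S$ consisting of $N$ admissible spheres, with record at most $N\bar v$, and a sphere $S^*$ of $\mathcal S$ with the following property. Suppose a vertex $y$ is joined to $\sigma y$ by a path in $\R^3$ meeting $\mathcal S$ at most $N/(2q)$ times. Then $S^*$ separates $a$ from $y$, and $S^*$ misses every path from $y$ that meets $\mathcal S$ fewer than $N/(4q)$ times.
\end{lemma}

\begin{proof}
A mod 2 cycle missing $Ga$ has a \emph{class} in $\Z_2^{\,q}/\langle(1,\dots,1)\rangle$, given by its intersection numbers with paths between points of $Ga$. A sphere is admissible when its class is nonzero. The paths may be taken in $Y$, so $G$ preserves admissibility.

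\emph{Exchanging.} We claim that any $N$ admissible spheres can be replaced by $N$ disjoint ones with the same total record. Add them one at a time. At each stage we have a disjoint family and one further sphere, which we make transverse to it. The union has only double circles, missing the edges, and near each the union is the product of a circle and a cross. We remove the circles one by one, allowing immersed spheres along the way.

Suppose a double circle lies on two different spheres, with classes $x_1,x_2\neq0$. It cuts each into two disks, and there are two ways to reglue the four disks in adjacent pairs. For some $z$, they give spheres with classes
\[
(z,\ z+x_1+x_2)\qquad\text{or}\qquad(z+x_1,\ z+x_2).
\]
The sets $\{0,x_1+x_2\}$ and $\{x_1,x_2\}$ are disjoint, so one of the choices gives two nonzero classes. Suppose instead that the double circle lies on one sphere. Its two preimages bound disjoint disks, and interchanging these disks gives one sphere of the same class. In both cases a small rounding removes the circle and keeps the total record. This proves the claim.

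\emph{An invariant record.} Let $\mathcal V$ be the set of records of admissible spheres, ordered coordinatewise. By Dickson's lemma its set $\mathcal V_0$ of minimal elements is finite. So $\{v\in\conv\mathcal V_0: v\le\bar v\}$ is a nonempty $G$-invariant rational polytope. Minimize the sum of the coordinates on it and average a rational minimizer over $G$. The result is a rational invariant vector $v^*\le\bar v$ that is minimal in $\conv\mathcal V$. By the claim, for some $N$ there are $N$ disjoint admissible spheres with total record $Nv^*$.

Now apply Kneser's normalization. Each move is either an isotopy across an edge or a surgery along a disk missing the edges. A surgery splits a sphere in two. At least one of the two is admissible, and we keep only that one. No move raises any entry of the record, so by minimality the record stays $Nv^*$. We arrive at a normal surface $\mathcal S$.

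A normal surface is determined, up to normal isotopy, by its record. Hence $g\mathcal S$ is normally isotopic to $\mathcal S$ for every $g$. If $d(y,z)$ is the number of spheres of $\mathcal S$ separating the vertices $y$ and $z$, it follows that $d(gy,gz)=d(y,z)$.

\emph{Counting.} Every sphere of $\mathcal S$ separates $\sigma^ia$ from $\sigma^{i+1}a$ for some $i$. By the pigeonhole principle and invariance, $n:=d(a,\sigma a)\ge N/q$. List the spheres separating $a$ from $\sigma a$ in order from $a$, and let $S^*$ be the first.

Suppose $d(y,\sigma y)\le N/(2q)$. We have $d(y,\sigma a)\le d(y,\sigma y)+d(y,a)$. So the number of listed spheres that also separate $a$ from $y$ is
\[
\tfrac12\bigl(d(a,y)+n-d(y,\sigma a)\bigr)\ \ge\ \tfrac12\bigl(n-d(y,\sigma y)\bigr)\ \ge\ \frac N{4q}.
\]
These spheres form an initial segment of the list, and a path from $y$ to $S^*$ meets them all.
\end{proof}

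\begin{proof}[Proof of Lemma \ref{lm:enclose}]
We may take $O$ to be a round ball about $x$, inside $\frac12\Omega$ and containing no component of $F$. Choose concentric round balls $D\subset D'$ with $GD\subset\inter D'$ and $GD'\subset O$. Let $V$ be an invariant open neighborhood of $x$ with closure in $\inter D$.

Enlarging $A$ slightly, we may assume it is a connected polyhedron. Fix $a\in A$. Approximate the given sphere by a PL sphere and take a collar of it in $V\setminus GA$, with levels $S_t$, $0\le t\le1$. The function $t$ is Lipschitz on the collar. So there is a $\Lambda$ such that, for every rectifiable path $p$,
\begin{equation}\label{eq:coarea}
\int_0^1\#(p\cap S_t)\,dt\le\Lambda\operatorname{length}(p).
\end{equation}

\emph{The test graph.} Take a harness whose mesh is small compared with the gaps between $GD$, $\partial D'$ and $\partial O$. For small $\rho_0$, let $X$ be the union of the tetrahedra that meet $D'\cap\{\rho\ge\rho_0\}$. This is a finite complex in $O\setminus F$ with $A$ in its interior. Each face of its frontier $\Fr X$ is either \emph{far}, meaning that it misses $GD$, or \emph{low}, meaning that $\rho<\rho_0$ on it. We use the same words for the edges and vertices of these faces.

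Let $\Gamma$ consist of the low edges and the leashes of the low vertices, and put $\varepsilon=1/(5q)$. By (iii) we can fix $\rho_0$ so small that each low edge and each of these leashes costs less than $\varepsilon/\Lambda$. We also arrange that the spindles of $\Gamma$ and their translates miss $GA$, and that those meeting the collar lie in $V$.

For an edge $e$ put $c_t(e)=\frac1q\sum_g\#(p_{g,e}\cap S_t)$. For almost every $t$, the sphere $S_t$ is transverse to the paths $p_{g,e}$ and misses the limit points of the leashes and all translates of vertices of $\Gamma$. There are finitely many low edges and leashes. By \eqref{eq:coarea} and the law of large numbers, we can pick such levels $S_1,\dots,S_k$ so that the mean of $c_t$ over these levels is less than $\varepsilon$ on each low edge, and has sum less than $\varepsilon$ along each leash.

The limit point of a leash has a neighborhood that misses every $S_i$ and every translated spindle meeting some $S_i$. Cut each leash off at a vertex $u$ very deep inside this neighborhood. Now $\Gamma$ is finite.

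\emph{Passing to a PL action.} By (B), replace the action by a very close PL action, which we use for the rest of this proof. Condition (i) persists for the finitely many spindles of $\Gamma$. Outside tiny balls about its ends, which the $S_i$ miss, $p_{g,e}$ is a compact subset of $g(\inter P_e)$, and this persists too. Inside those balls we reconnect it to the new ends, using the convexity of $P_e$. So the numbers $\#(p_{g,e}\cap S_i)$ are unchanged.

Put each $S_i$ in general position and apply Lemma \ref{lm:fold} in every ball $gP_e$ that it meets, for $e\subset\Gamma$ and $g\in G$. By (i) these changes do not interfere. We obtain spheres $S_i'$ with
\[
\#(ge\cap S'_i)\le\#(p_{g,e}\cap S_i).
\]
They still miss $GA$ and separate $a$ from $\sigma a$, and their translates lie in $\inter D$. At the end $u$ of each leash, add the short segment from $u$ to $\sigma u$. By the choice of $u$, the $S_i'$ miss all translates of these segments.

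Let $Y$ be a compact connected invariant 3-manifold in the chart containing $D'$, $X$ and $\Gamma$. Give it a fine invariant triangulation in which $A$, $X$, $\Gamma$ and the added segments are subcomplexes. Apply Lemma \ref{lm:exchange} with $\bar v$ the mean record of the spheres $gS_i'$, perturbed to general position.

A normal surface misses every subcomplex on whose edges its record vanishes. So $\mathcal S$ lies in $D$ and misses $A$ and the added segments. It meets each low edge, each leash and each translate of a leash fewer than $\varepsilon N$ times.

A low vertex $y$ is joined to $\sigma y$ by its leash, the added segment and the translated leash. This path meets $\mathcal S$ fewer than $2\varepsilon N<N/(2q)$ times. A far vertex $y$ is joined to $\sigma y$ outside $D$. Since $\varepsilon<1/(4q)$, the sphere $S^*$ misses every edge of $\Fr X$ and separates $a$ from every vertex of $\Fr X$.

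\emph{The ball.} Let $X_0$ be the component of $X$ containing $A$, and let $z$ be a vertex of $X_0$ with largest first coordinate. In general position $S^*$ meets the faces of $\Fr X$ in circles. Surger along an innermost one and keep the sphere that separates $a$ from $z$. Repeating, we reach a sphere that misses $A$ and $\Fr X$ and separates $a$ from $z$. It must meet $X_0$, so it lies in the interior of $X_0$. Then $z$ is outside it and $A$ is inside.

The ball it bounds lies in $O$, and its boundary misses $F$. If the ball met $F$ it would contain a whole component of $F$, which we excluded.
\end{proof}

To supply the sphere that Lemma \ref{lm:enclose} asks for, we look at the approximating actions.

\begin{lemma}\label{lm:balls}
Suppose a finite group $H$ acting on $M$ fixes $x$. Each neighborhood $W$ of $x$ contains an open neighborhood $W^0$ such that every sufficiently close PL action of $H$ has an invariant PL ball $B$ with $W^0\subset B\subset W$.
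\end{lemma}

\begin{proof}
Choose round balls $W^0\subset D_1\subset D_2\subset W$ about $x$, the translates of the closure of each lying in the interior of the next. For a close PL action, let $C\subset\inter D_1$ and $Z\subset D_2$ be invariant regular neighborhoods of $HW^0$ and $HD_1$. Both are connected, and the sphere $\partial D_1\subset Z\setminus C$ encloses $C$. So one of the spheres given by (D) for $Z\setminus\inter C$ encloses $C$. Let $B$ be the ball it bounds. Each $hB$ is a ball containing $C$, with boundary equal to or disjoint from $\partial B$. Thus $B$ and $hB$ are nested, and since $h$ has finite order they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Let $x$ lie on a mirror. Given $O$, take $V$ from Lemma \ref{lm:enclose}, valid for both sides. Take an invariant open $V_0\subset V^0$, with $V^0$ from Lemma \ref{lm:balls}. Let $\gamma$ be a loop in $V_0\setminus F$.

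A close PL involution has an invariant ball $B$ with $V_0\subset B\subset V$, on which it reverses orientation. Applying Lemma \ref{lm:balls} at two points of $F\cap V_0$ shows that it has more than one fixed point in $B$. So its fixed set in $B$ is a disk, which divides $B$ into two balls that it interchanges.

For a close enough approximation this disk stays a definite distance from $\gamma$ and $\sigma\gamma$, and they lie in different halves. The boundary of a half therefore separates them. By Lemma \ref{lm:enclose}, $\gamma$ contracts in $O\setminus F$, and by (C) the mirror is tame. A tame 2-sphere divides $S^3$ into two balls, which gives the last assertion.
\end{proof}

Around an axis there are no sides, so a graph is no longer automatically disjoint from its translates. Keeping them apart costs something in the exponent.

\begin{thm}\label{thm:all}
Every $\frac9{10}$-H\"older action of a finite group on $M$ is topologically conjugate to a smooth action.
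\end{thm}

We first treat $G=\langle\sigma\rangle$ of prime order, with $x$ on an axis and $\alpha=9/10$.

\begin{lemma}\label{lm:axis}
There are harnesses of arbitrarily small mesh at $x$.
\end{lemma}

\begin{proof}
Let $\delta(y)$ be the diameter of the orbit $Gy$. This function is invariant and $\alpha$-H\"older, and $\delta\lesssim\rho^\alpha$. Near $x$ we also have
\begin{equation}\label{eq:delta}
\delta(y)\lesssim|gy-y|^\alpha\quad(g\neq1),\qquad\qquad\rho(y)\lesssim\delta(y)^{\alpha^3}.
\end{equation}
The first bound holds because $g$ generates $G$.

For the second, give $S^3$ a free $G$-cell structure with one orbit of cells in each dimension. Map it equivariantly to the chart, sending the vertices to $Gy$, coning off one cell of each higher dimension linearly, and translating. Inductively the image of the $j$-skeleton lies within distance $\lesssim\delta^{\alpha^j}$ of $y$. If the image missed $F$, the classifying map of the lens space $S^3/G$ would factor through a 3-manifold with no compact component. That is impossible, since this map is nonzero on $H^3(\,\cdot\,;\Z_q)$.

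Put $\ell=c\,\delta^{5/4}$ with $c$ small. Over distances $\lesssim\ell$ the function $\delta$ changes by $\lesssim\ell^\alpha\ll\delta$. So the Whitney construction gives a triangulation off $F$ whose simplices have finitely many shapes and size comparable to $\ell$. Move each vertex independently and uniformly at random in a ball whose radius is a small fixed multiple of $\ell$. The result is a triangulation with uniformly nondegenerate simplices. In the next two paragraphs the implied constants do not depend on $c$.

For edges $e,e'$ and $g\neq1$, consider the bad event $\dist(e,ge')<\ell^2$, with $\ell$ evaluated at the unperturbed $e$. It can occur only if $g$ carries some point within $O(\ell)$ of $e'$ to a point within $O(\ell)$ of $e$. In that case $\ell$ is comparable at the two edges, because $\delta$ is invariant. They have no common vertex, because $|gy-y|\gtrsim\delta^{10/9}\gg\ell$ by \eqref{eq:delta}. Given one of the two edges, the other is confined to a set of diameter $\lesssim\ell^\alpha$. So each vertex takes part in $\lesssim\ell^{3\alpha-3}=\ell^{-3/10}$ bad events.

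Condition on $e'$. The curve $ge'$ is covered by $\lesssim\ell^{1-2/\alpha}$ balls of radius $\ell^2$. Each point of the random segment $e$ has probability density $\lesssim\ell^{-3}$, so $e$ comes within $\ell^2$ of a given one of these balls with probability $\lesssim\ell^2$. The bad event therefore has probability $\lesssim\ell^{3-2/\alpha}=\ell^{7/9}$.

For small $c$, the probabilities of the bad events involving any one vertex sum to less than $1/16$. Each event involves four vertices. By the Lov\'asz local lemma \cite[Chapter 5]{AS16} and compactness, some position of the vertices avoids all bad events.

Give $e$ a spindle of width $w=\ell^{5/2}$ with narrow conical ends. Its translates lie within distance $\lesssim w^\alpha=\ell^{9/4}\ll\ell^2$ of the translates of $e$, so (i) holds. Here $\theta=10/81$, and Lemma \ref{lm:cost} and \eqref{eq:delta} give
\[
\lambda(e)\lesssim\ell\cdot\ell^{-25/81}\lesssim\ell\cdot\rho^{-3/5},
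\]
since $\frac{25}{81}\cdot\frac54\cdot\alpha^{-3}<\frac35$. As before, let the leash of $y$ follow the segment to a nearest point of $F$. Its cost is $\lesssim\int_0^{\rho(y)}s^{-3/5}\,ds$, which gives (iii).
\end{proof}

\begin{lemma}\label{lm:page}
The axes of $\sigma$ are tame.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:axis} the conclusion of Lemma \ref{lm:enclose} holds at $x$. That conclusion is purely topological, so by (B) we may assume the action is PL off $F$.

Given $O$, take $V$ from Lemma \ref{lm:enclose}. Using Lemma \ref{lm:balls} twice, choose invariant open neighborhoods $V_0\subset V_1\subset V_2\subset V$ of $x$ and an arc $J\subset F\cap V_2$ with $F\cap\overline V_1\subset\inter J$, so that close approximations have invariant balls
\[
V_0\subset B^-\subset V_1,\qquad V_2\subset B^+\subset V.
\]
Let $\gamma$ be a loop that is null-homologous in $V_0\setminus F$. We may assume it is polygonal and embeds in the quotient. By (C) it suffices to contract $\gamma$ in $O\setminus F$. We do so by writing it as a product of loops that are split from their translates.

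\emph{A chain of balls.} Cut $J$ at points $x_0,\dots,x_m$ into arcs $J_1,\dots,J_m$, with $m\ge2$. By Lemma \ref{lm:balls} we can make them so short that each $J_i$ has a neighborhood $N_i$ which, for every close approximation, lies in an invariant ball $\widehat B_i\subset V_2\setminus G\gamma$. Put $J_0=\overline{F\setminus J}$ and $N_0=M\setminus\overline V_1$. Read indices modulo $m+1$, so that $x_i\in J_i\cap J_{i+1}$.

Choose disjoint closed neighborhoods $W_i\subset N_i\cap N_{i+1}$ of the $x_i$ that miss all other $J_j$. Take $W_i^0$ from Lemma \ref{lm:balls}. Choose disjoint invariant compact neighborhoods $E_i\subset N_i$ of the sets $J_i\setminus(W^0_{i-1}\cup W^0_i)$, with $E_i$ missing $W_j$ for $j\neq i-1,i$.

By (B) there is a close PL action that agrees with the given one outside $\bigcup_i(E_i\cup W^0_i)$. For this action take invariant balls $B_i$ with $W_i^0\subset B_i\subset W_i$, and replace each $E_i$ by its orbit. The $E_i$ remain disjoint.

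By the Smith conjecture \cite{MB84}, the new action is a standard rotation on each invariant ball. Coning off $\partial B^+$ thus gives a standard rotation of $S^3$. Replace $E_0$ by the union of $E_0\cap B^+$ and the cone, and put $\widehat B_0=S^3\setminus\inter B^-$. For every $i$, the ball $\widehat B_i$ now contains $B_{i-1}\cup E_i\cup B_i$ and misses $G\gamma$.

\emph{A disk spanning the axis.} Pass to the quotient sphere, keeping the same letters. The axis becomes an unknot $K$, which meets each $B_i$ and $\widehat B_i$ in an unknotted arc. It has linking number zero with $\gamma$, because for a close approximation the axis misses a 2-chain bounded by $\gamma$ upstairs.

Choose a disk $\Pi$ bounded by $K$ and meeting $\gamma$ transversely in as few points as possible. Call these points punctures. By minimality and the loop theorem, $\inter\Pi\setminus\gamma$ is $\pi_1$-injective in $S^3\setminus(K\cup\gamma)$. After an isotopy supported near the $B_i$, each $\Pi\cap B_i$ is a single half-disk $h_i$ along $K$.

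We claim that all the punctures lie in one component of $\Pi\setminus\bigcup_i(B_i\cup E_i)$. Regard $\Pi$ as a disk in a 2-sphere. The connected set $C=K\cup\bigcup_ih_i$ does not separate the punctures.

Nor does $\Pi\cap\widehat B_i$. Otherwise some circle in $\inter\Pi$, lying in a slight enlargement of $\widehat B_i$, would separate two punctures. This circle has linking number zero with $K$, so it contracts in the enlarged ball minus $K$, whose fundamental group is $\Z$. That contradicts $\pi_1$-injectivity.

Now use Janiszewski's theorem: if two compact subsets of $S^2$ have connected intersection and neither separates two given points, then their union does not. Put $C_i=h_{i-1}\cup h_i\cup(K\cap\widehat B_i)$, a connected set. Then $C_i\cup(\Pi\cap E_i)$ lies in $\Pi\cap\widehat B_i$ and meets $C$ exactly in $C_i$. So $C\cup(\Pi\cap E_i)$ does not separate the punctures. Any two of these sets meet exactly in $C$, so by induction their union does not separate the punctures either. This proves the claim.

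\emph{Splitting the loop.} Join the punctures by a tree in that component. Let $R$ be a thin regular neighborhood of the union of $\gamma$ and the tree. Its preimage lies in $B^+$, in the region where the two actions agree, and $R\cap\Pi$ is a disk or is empty. Since $\gamma$ has intersection number zero with $\Pi$, van Kampen's theorem writes it in $\pi_1(R)$ as a product of conjugates of loops in $R\setminus\Pi$.

Each lift $A$ of such a loop is a loop in an open sector between consecutive lifts of $\Pi$, and its translates lie in the other sectors. The boundary of a slightly shrunken sector separates $A$ from its translates. The cone is a ball missing $GA$, so this sphere can be isotoped off the cone, into $B^+\subset V$, without meeting $GA$. By Lemma \ref{lm:enclose}, $A$ contracts in $O\setminus F$. Lifting the product shows that $\gamma$ does too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
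Kwasik and Lee \cite{KL88} proved that a finite group action on a closed 3-manifold is conjugate to a smooth action if the fixed set $M^H$ of every subgroup $H$ is tame; see also \cite{Gri22}. For $H$ of prime order this holds by Theorem \ref{thm:mirror} and Lemma \ref{lm:page}.

If $H$ is solvable, $M^H$ is a submanifold, as one sees by taking fixed sets along a composition series. Suppose $H$ is not solvable and fixes a point. By Lemma \ref{lm:balls} it acts faithfully on a 2-sphere, so it contains the rotation group $A_5$, and hence an orientation-preserving $\Z_2\times\Z_2$. By Borel's formula \cite[Chapter XIII]{Bor60} the fixed point is isolated.

So for $H\ne1$, each component of $M^H$ is a point, an axis or mirror of an element of prime order, or a simple closed curve in a mirror. All of these are tame.
\end{proof}

\section{Discussion}

The H\"older condition is used only to build a harness. What the rest of the proof shows is that a fixed set with fine harnesses at all its points is tame. The maps themselves are never differentiated, and the fixed set is not assumed to have measure zero. Bi-Lipschitz actions, with any constant, are a special case.

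The golden ratio comes from paying the H\"older exponent twice in Lemma \ref{lm:cost}. The inverse map limits how thick the image of a spindle is, and the forward map limits how long a step can be taken inside it. We have no reason to think that either threshold is sharp, and $9/10$ was chosen for easy arithmetic. Dimension three is essential, since \cite{FS22} gives wild Lipschitz involutions of $S^n$ for all $n\ge4$.

Below the thresholds our estimate for the cost of a leash diverges. A proof of the full Gap Conjecture along these lines would have to distinguish winding that can be removed from winding that is forced by the topology, and show that the second kind needs exponentially much room. We do not know how to do this.

\section{Acknowledgements}

The scheme of recording, exchanging and counting has a loose parallel in \cite{Fre23}, and the problem is from \cite{FS22}. Obtaining equivariant surfaces by cutting and pasting surfaces of least weight is due to Dunwoody \cite{Dun85} and Jaco and Rubinstein \cite{JR89}, following Meeks and Yau \cite{MY80}. Lemma \ref{lm:exchange} is a version of their idea with a separate bound on each edge. The folds in Lemma \ref{lm:fold} are those of Stallings \cite{Sta83}.

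\begin{thebibliography}{DPT25}

\bibitem[AS16]{AS16} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem[Bin52]{Bin52} R. H. Bing, \emph{A homeomorphism between the 3-sphere and the sum of two solid horned spheres}, Ann. Math. \textbf{56} (1952), 354--362.

\bibitem[Bin61]{Bin61} R. H. Bing, \emph{A surface is tame if its complement is 1-ULC}, Trans. Amer. Math. Soc. \textbf{101} (1961), 294--305.

\bibitem[Bor60]{Bor60} A. Borel et al., \emph{Seminar on transformation groups}, Ann. Math. Studies 46, Princeton University Press, 1960.

\bibitem[Can73]{Can73} J. W. Cannon, \emph{ULC properties in neighbourhoods of embedded surfaces and curves in $E^3$}, Canad. J. Math. \textbf{25} (1973), 31--73.

\bibitem[DPT25]{DPT25} G. C. David, P. Pankka and J. T. Tyson, \emph{The Heinonen--Semmes problems after thirty years} (2025), arXiv:2510.19179.

\bibitem[Dun85]{Dun85} M. J. Dunwoody, \emph{An equivariant sphere theorem}, Bull. London Math. Soc. \textbf{17} (1985), 437--448.

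\bibitem[Fre23]{Fre23} M. H. Freedman, \emph{Packing meets topology} (2023), arXiv:2301.00295.

\bibitem[FS22]{FS22} M. Freedman and M. Starbird, \emph{The geometry of the Bing involution} (2022), arXiv:2209.07597.

\bibitem[Gri22]{Gri22} L. Grillet, \emph{Smoothing finite-order bilipschitz homeomorphisms of 3-manifolds} (2022), arXiv:2202.07294.

\bibitem[Ham07]{Ham07} D. H. Hamilton, \emph{The Riemann mapping theorem for $\R^3$}, lecture notes, Stony Brook, 2007.

\bibitem[HS97]{HS97} J. Heinonen and S. Semmes, \emph{Thirty-three yes or no questions about mappings, measures, and metrics}, Conform. Geom. Dyn. \textbf{1} (1997), 1--12.

\bibitem[JR89]{JR89} W. Jaco and J. H. Rubinstein, \emph{PL equivariant surgery and invariant decompositions of 3-manifolds}, Adv. Math. \textbf{73} (1989), 149--191.

\bibitem[KL88]{KL88} S. Kwasik and K. B. Lee, \emph{Locally linear actions on three-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{104} (1988), 253--260.

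\bibitem[MB84]{MB84} J. W. Morgan and H. Bass (eds.), \emph{The Smith conjecture}, Academic Press, 1984.

\bibitem[MP23]{MP23} F. Manin and E. Portnoy, \emph{On Freedman's link packings} (2023), arXiv:2308.08064.

\bibitem[MY80]{MY80} W. H. Meeks and S.-T. Yau, \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. Math. \textbf{112} (1980), 441--484.

\bibitem[MZ54]{MZ54} D. Montgomery and L. Zippin, \emph{Examples of transformation groups}, Proc. Amer. Math. Soc. \textbf{5} (1954), 460--465.

\bibitem[OP19]{OP19} J. Onninen and P. Pankka, \emph{Bing meets Sobolev} (2019), arXiv:1908.09193.

\bibitem[Par21]{Par21} J. Pardon, \emph{Smoothing finite group actions on three-manifolds}, Duke Math. J. \textbf{170} (2021), 1043--1084.

\bibitem[Sta83]{Sta83} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

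\end{thebibliography}

\end{document}
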